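\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Pin}{\mathsf P_\alpha}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\av}{av}

\title{Minimax Risk of Compact Operators Beyond Hilbert Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Pinsker's theorem gives the sharp minimax risk, under $L^2$ loss, for the image of the $L^2$ ball under a compact operator. We find an explicit phase-space formula for $L^p$ balls and $L^q$ loss, and we determine exactly when it is valid. For an operator with a local Weyl law, the formula holds for all $1\le q\le2\le p\le\infty$ if and only if the normalized fourth moment of the spectral function tends to zero. This is the case for tensor products of elliptic pseudodifferential operators with a common Weyl exponent, and never for a single elliptic operator. For Sobolev balls of mixed smoothness $r$, we obtain the sharp constant whenever $p>1$ and $\max\{q,2\}<\min\{p,2\}(2r+1)$. For isotropic Sobolev balls, the formula fails in each fixed dimension and becomes exact as the dimension grows. The main tool is a Bernstein--von Mises theorem that holds uniformly over all priors.
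\end{abstract}

\section{Introduction}

Minimax risk measures how accurately the members of a function class can be recovered from noisy data. Its order of magnitude is known for most classical smoothness classes and losses \cite{Nem,DJKP,John}, but its leading constant is known in few cases. The principal one is Pinsker's theorem \cite{Pin}, which covers ellipsoids in Hilbert space. Allard \cite{All} expressed this theorem through the eigenvalue-counting function. Allard and B\"olcskei \cite{AB} then combined it with Weyl asymptotics and wrote the entropy and the minimax risk of a hypoelliptic pseudodifferential operator as integrals over phase space. They read their result as evidence that Pinsker's formula expresses a general geometric principle of estimation.

In these results, both the constraint and the loss are quadratic, so that the problem can be diagonalized. The present paper asks how much of the principle remains when neither is quadratic.

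Let $(X,\mu)$ be a standard probability space. Let $T$ be a compact, positive, self-adjoint operator on the real space $L^2(X)$, with nonzero eigenvalues $\lambda_j$ and orthonormal eigenfunctions $\phi_j$. We observe
\[
 y_j=\langle Tu,\phi_j\rangle+\kappa\xi_j,\qquad j\ge1,
\]
where the $\xi_j$ are independent standard normal variables, and we study
\begin{equation}\label{eq:risk}
 R_{p,q}(\kappa)\coloneqq\inf_{\hat f}\ \sup_{\|u\|_p\le1}\bigl(\E\|\hat f-Tu\|_q^q\bigr)^{2/q},\qquad \kappa\to0 .
\end{equation}
Suppose that $M(\lambda)=\#\{j:\lambda_j\ge\lambda\}$ is regularly varying at zero with index $-\alpha<0$, and choose $\lambda_\kappa$ with $\lambda_\kappa^2\sim\kappa^2M(\lambda_\kappa)$. Pinsker's theorem then takes the form
\begin{equation}\label{eq:pinsker}
 R_{2,2}(\kappa)\sim\Pin\lambda_\kappa^2,\qquad
 \Pin\coloneqq\frac1\theta\Bigl(\frac{\theta}{\alpha+1}\Bigr)^{1-\theta},\qquad
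 \theta\coloneqq\frac{\alpha}{\alpha+2}.
\end{equation}

Three kinds of sharp results are available away from $p=q=2$. Korostelev \cite{Kor} and Donoho \cite{Don} treated H\"older balls under uniform loss. Donoho and Johnstone \cite{DJ} described the quadratic risk of Besov bodies through scalar Bayes problems. Guerre and Tsybakov \cite{GT} found the $L^q$ constants for classes of analytic functions, where the bias is negligible. For classes of finite smoothness, the bias is as large as the noise, and its $L^q$ norm is not a spectral quantity. We know of no earlier explicit constant for a Sobolev ball under $L^q$ loss with $q<\infty$ and $(p,q)\ne(2,2)$.

Our answer involves the spectral function and its normalized fourth moment,
\begin{equation}\label{eq:energy}
 e_\lambda(x,y)\coloneqq\sum_{\lambda_j\ge\lambda}\phi_j(x)\phi_j(y),\qquad
 \En(\lambda)\coloneqq\frac1{M(\lambda)^3}\iint e_\lambda(x,y)^4\,d\mu(x)\,d\mu(y).
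\end{equation}
We call $\En$ the \emph{energy}. Let $\varrho(x)=\lim_{\lambda\to0}e_\lambda(x,x)/M(\lambda)$. For a pseudodifferential operator, this is the spatial density of the normalized phase-space volume. Let $\gamma_q$ be the $L^q$ norm of a standard normal variable, and let $1/p+1/p'=1$. Theorem~\ref{thm:main} states that
\begin{equation}\label{eq:formula}
 R_{p,q}(\kappa)\sim\gamma_q^2\,\gamma_{p'}^{2\theta}\,\|\varrho\|_\nu^{1-\theta}\,\Pin\lambda_\kappa^2,
 \qquad\text{where}\quad \frac{1-\theta}{2\nu}=\frac1q-\frac\theta p,
\end{equation}
holds for all $1\le q\le2\le p\le\infty$ if and only if $\En(\lambda)\to0$. Thus there is a phase-space formula outside Hilbert space, but its validity is decided by the spectral function off the diagonal, on which the Weyl law gives no information.

Section~\ref{sec:main} contains this characterization and the Bernstein--von Mises theorem behind it. Section~\ref{sec:appl} applies it to pseudodifferential operators and Sobolev spaces, and extends it to $p<2$ and $q>2$ for spaces of mixed smoothness. The proofs are in Section~\ref{sec:proofs}. Appendix~\ref{sec:review} states the known results that we use.

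\paragraph{Notation.}
We write $\mathcal B_p$ for the unit ball of $L^p(X)$ and $\zeta$ for a standard normal variable. Integrals without a specified measure are taken against $\mu$. For $k>0$, we put $\|F\|_k=(\int|F|^k)^{1/k}$ and, if $F$ is random, $\|F\|_{[k]}=(\E\int|F|^k)^{1/k}$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{\HS}$. Functions are identified with multiplication operators. If $D$ is a finite-rank operator with kernel $D(x,y)$, then $\diag D$ is the function $D(x,x)$. The projection with kernel $e_\lambda$ is $P_\lambda$. Finally, $\mathcal W_k$ is the Wasserstein distance of order $k$, $\mathrm{KL}$ is relative entropy, $\mathrm I(\cdot\,;\cdot)$ is mutual information, and $\ln_+=\max\{\ln,0\}$.

\section{Minimax Risk and the Energy of the Spectral Function}\label{sec:main}

We say that $T$ \emph{obeys a local Weyl law} if the following conditions hold.
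\begin{itemize}
\item[(W1)] $M$ is regularly varying at zero with index $-\alpha<0$.
\item[(W2)] There is a constant $C_0$ with $e_\lambda(x,x)\le C_0M(\lambda)$ for all $\lambda$ and almost all $x$. As $\lambda\to0$, the ratio $e_\lambda(x,x)/M(\lambda)$ converges in measure to a function $\varrho$ that is bounded away from zero.
\item[(W3)] $\|(I-P_\lambda)\varrho P_\lambda\|_{\HS}^2=o(M(\lambda))$ as $\lambda\to0$.
\end{itemize}
Condition (W3) is empty when $\varrho$ is constant. For a Fourier multiplier on a torus, only (W1) is a restriction. In that case $M^3\En$ is the additive energy of the set of frequencies with eigenvalue at least $\lambda$, that is, the number of solutions of $k_1+k_2=k_3+k_4$ in this set.

\begin{theorem}\label{thm:main}
Let $T$ obey a local Weyl law. The following statements are equivalent.
\begin{itemize}
\item[(i)] $\En(\lambda)\to0$ as $\lambda\to0$.
\item[(ii)] Formula \eqref{eq:formula} holds for all $1\le q\le2\le p\le\infty$.
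\item[(iii)] Formula \eqref{eq:formula} holds for $p=2$ and one $q\in[1,2)$.
\end{itemize}
Moreover, if $\liminf_{\lambda\to0}\En(\lambda)>0$, then
\begin{equation}\label{eq:strict}
 \liminf_{\kappa\to0}\frac{R_{2,q}(\kappa)}{R_{2,2}(\kappa)}>\gamma_q^2\|\varrho\|_\nu^{1-\theta},\qquad 1\le q<2 .
\end{equation}
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof-main}.
\end{proof}

For example, if $\varrho\equiv1$ and the energy tends to zero, then $R_{2,1}\sim(2/\pi)R_{2,2}$ and $R_{\infty,2}\sim(2/\pi)^\theta R_{2,2}$.

The factors in \eqref{eq:formula} have the following meaning. The optimal error is asymptotically normal at almost every point, which produces $\gamma_q$. The hardest signals have the form $u=|G|^{p'-1}\operatorname{sgn}G$, up to a weight, with $G$ a Gaussian field. Only the part of $u$ that is linear in $G$ lies at observable frequencies, and this produces $\gamma_{p'}$. The same Gaussian moment arises from the same nonlinearity in the $L^p$ Grothendieck problem \cite{KNS}. The factor $\|\varrho\|_\nu^{1-\theta}$ comes from the least favorable distribution of the signal over $X$.

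The difficulty in the upper bound is that the bias of a linear filter need not look normal. We remove its non-normal part by subtracting a posterior mean computed from a small fraction of the data. The next theorem shows that this works whatever the prior is.

\begin{theorem}\label{thm:bvm}
Given $C_0,k\ge1$ and $\eta>0$, there exists $\En_0>0$ with the following property. Let $E\subset L^2(X)$ have dimension $N$, and suppose that the kernel $e$ of the projection onto $E$ satisfies
\[
 e(x,x)\le C_0N,\qquad \iint e^4\le\En_0N^3 .
\]
Let $U$ be any random element of $E$, and let $L$ be an operator on $E$ with $\|L\|\le1$. Let $\xi$ be standard Gaussian in $E$ and $t$ uniform on $[1,2]$, with $U,\xi,t$ independent. Denote by $\pi_x$ the conditional law of $(LU)(x)$ given $t$ and $U+(Nt)^{-1/2}\xi$, and by $\pi_x^{\mathrm G}$ the normal law with the same mean and variance. Then
\[
 \E\int\mathcal W_k(\pi_x,\pi_x^{\mathrm G})^k\,d\mu(x)\le\eta .
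\]
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof-bvm}.
\end{proof}

Bernstein--von Mises theorems usually require a regular prior and a dominant likelihood \cite{CN}, or specific structure in the prior and the design \cite{LDM}. Theorem~\ref{thm:bvm} is closer in spirit to the results of Sudakov \cite{Sud}, Diaconis and Freedman \cite{DF}, and Reeves \cite{Ree} on random projections. Here, however, the directions are the prescribed point evaluations. Averaging over the noise level is an idea from stochastic localization, where it is used to control the posterior covariance \cite{Eld,EM}. Our proof adds a bound on the expected posterior cumulant tensors of all orders.

\section{Applications to Sobolev Spaces}\label{sec:appl}

Let $X$ be a closed manifold of dimension $d$, and let $\mu$ have a smooth positive density. By an \emph{elliptic operator} we mean a positive, self-adjoint, injective, classical elliptic pseudodifferential operator of order $-s<0$. With $\sigma$ its principal symbol, in the convention with phase $e^{2\pi ix\cdot\omega}$, we define the Weyl exponent $\alpha=d/s$ and the volume density $V$ by
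\[
 V(x)\,d\mu(x)=\operatorname{vol}\{\omega:\sigma(x,\omega)>1\}\,dx .
\]

\begin{theorem}\label{thm:products}
\begin{itemize}
\item[(a)] An elliptic operator obeys a local Weyl law with $M(\lambda)\sim\|V\|_1\lambda^{-\alpha}$ and $\varrho=V/\|V\|_1$. Its energy is bounded away from zero, so \eqref{eq:strict} holds.
\item[(b)] Let $k\ge2$, and let $T_1,\dots,T_k$ be any operators obeying local Weyl laws with $M_i(\lambda)\sim c_i\lambda^{-\alpha}$. Then $T_1\otimes\dots\otimes T_k$ obeys a local Weyl law with
\[
 M(\lambda)\sim\frac{c_1\cdots c_k}{(k-1)!}\,\lambda^{-\alpha}\bigl(\alpha\ln\lambda^{-1}\bigr)^{k-1},\qquad
 \varrho=\varrho_1\otimes\dots\otimes\varrho_k,\qquad \En(\lambda)=O\bigl((\ln\lambda)^{-2}\bigr).
\]
In particular, if the $T_i$ are elliptic, then for all $1\le q\le2\le p\le\infty$,
\begin{equation}\label{eq:product-risk}
 R_{p,q}(\kappa)\sim\gamma_q^2\gamma_{p'}^{2\theta}\,\Pin
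 \left(\frac{\kappa^2(\theta\ln\kappa^{-2})^{k-1}}{(k-1)!}\prod_{i=1}^k\|V_i\|_\nu\right)^{1-\theta}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof-products}.
\end{proof}

The basic example is the operator
\begin{equation}\label{eq:mixed}
 T=\prod_{i=1}^d(I-\partial_i^2)^{-r/2}\qquad\text{on }\T^d=\R^d/\Z^d .
\end{equation}
Here $T\mathcal B_p$ is the unit ball of the Sobolev space of dominating mixed smoothness $r$ \cite{DTU}. Estimation under quadratic loss in spaces of this type is studied in \cite{Lin,Neu,IS}. Recent work on their entropy \cite{BNU,MT} concerns orders of magnitude. For these balls we can also reach the range $p<q$, where the estimator has to adapt to the local size of the signal.

\begin{theorem}\label{thm:mixed}
Let $d\ge2$, $r>0$, $1<p\le\infty$, and $1\le q<\infty$, and assume that
\begin{equation}\label{eq:range}
 \max\{q,2\}<\min\{p,2\}\,(2r+1).
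\end{equation}
Then the minimax risk of the operator \eqref{eq:mixed} satisfies
\[
 R_{p,q}(\kappa)\sim\gamma_q^2\,\gamma_{p'}^{\frac2{2r+1}}\,(2r+1)
 \left(\frac{r\,\kappa^2(\ln\kappa^{-2})^{d-1}}{\pi^d\,(d-1)!\,(r+1)(2r+1)^d}\right)^{\frac{2r}{2r+1}},\qquad\kappa\to0 .
\]
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof-mixed}.
\end{proof}

For $p\le2$, condition \eqref{eq:range} says that the ball is compact in $L^2$ and that $q<p(2r+1)$. The latter inequality defines the regular zone of \cite{Nem,DJKP}.

Our last result concerns the isotropic Sobolev balls of Pinsker's original problem.

\begin{corollary}\label{cor:iso}
Fix $\alpha>0$, and let $R^{(d)}_{p,q}$ be the minimax risk of $(I-\Delta)^{-s/2}$ on $\T^d$, where $s=d/\alpha$. For every $d$ and every $q\in[1,2)$, we have $\liminf_{\kappa\to0}R^{(d)}_{2,q}/R^{(d)}_{2,2}>\gamma_q^2$. On the other hand,
\[
 \lim_{d\to\infty}\ \limsup_{\kappa\to0}\left|\frac{R^{(d)}_{p,q}(\kappa)}{R^{(d)}_{2,2}(\kappa)}-\gamma_q^2\gamma_{p'}^{2\theta}\right|=0,
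 \qquad 1\le q\le2\le p\le\infty .
\]
\end{corollary}

\begin{proof}
See Section~\ref{sec:proof-iso}.
\end{proof}

We do not determine the constant when the energy stays positive, or outside the range \eqref{eq:range}. We also do not treat spaces of infinite measure, such as the domain $\R^d$ of \cite{AB}. Our upper bounds use the minimax theorem and so do not provide an efficient algorithm.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

Put $n=\lambda_\kappa^2/\kappa^2\sim M(\lambda_\kappa)$, and divide $T$ and the data by $\lambda_\kappa$. The noise level becomes $n^{-1/2}$ and the risk is divided by $\lambda_\kappa^2$. We keep the symbols $T,P_t,e_t,R_{p,q}$ for the rescaled objects and write $t_j=\lambda_j/\lambda_\kappa$. By (W1)--(W3) and Karamata's theorem, for each fixed $t>0$ we have, as $n\to\infty$,
\begin{gather}
 \|\diag P_t\|_\infty=O(n),\qquad \|n^{-1}\diag P_t-t^{-\alpha}\varrho\|_1\to0,\qquad \|[\varrho,P_t]\|_{\HS}^2=o(n),\label{eq:N1}\\
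 \frac1n\sum_j\ln_+(t_j/t)\to\frac{t^{-\alpha}}\alpha .\label{eq:N2}
\end{gather}
Statement (i) adds
\begin{equation}\label{eq:N3}
 \iint e_t^4=o(n^3).
\end{equation}
The proof that (i) implies (ii) uses only \eqref{eq:N1}--\eqref{eq:N3}. We will repeatedly need the fact that, for finite-rank operators,
\begin{equation}\label{eq:monotone}
 0\le D_1\le D_2\quad\Longrightarrow\quad\iint D_1(x,y)^4\le\iint D_2(x,y)^4 .
\end{equation}
Indeed, let $e$ be the kernel of the projection onto the range of $D_2$, and put $\Theta=\int e(x,\cdot)^{\otimes4}d\mu(x)$. The two integrals equal $\langle\Theta,D_i^{\otimes4}\Theta\rangle$, and $D_1^{\otimes4}\le D_2^{\otimes4}$.

\medskip\noindent\textbf{Symbols.}
A \emph{symbol} is a function $c(x,t)$ that depends continuously on $(\varrho(x),t)\in(0,\infty)^2$. We set
\[
 \langle c\rangle_K(x)=\varrho(x)\int_{1/K}^Kc(x,t)\,\alpha t^{-\alpha-1}dt,\qquad\langle c\rangle=\langle c\rangle_\infty .
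\]
The following lemma and Lemma~\ref{lem:pilot} below are proved at the end of this subsection.

\begin{lemma}\label{lem:calculus}
Fix $K>1$, and let $E$ be the range of $P=P_{1/K}-P_K$. There is a positivity-preserving unital algebra homomorphism $\Op$ from symbols to self-adjoint operators on $E$, depending on $n$, with these properties.
\begin{itemize}
\item[(a)] The operator $T'=\Op(t)$ commutes with $T$, and on $E$ we have $T'\le T$ and $\|T-T'\|\to0$.
\item[(b)] $\|\Op(w)-wP\|_{\HS}^2=o(n)$ for every symbol $w$ that does not depend on $t$.
\item[(c)] For every symbol $c$, the function $n^{-1}\diag\Op(c)$ is uniformly bounded and tends to $\langle c\rangle_K$ in $L^1$.
\end{itemize}
\end{lemma}

Let $c_\alpha=2/((\alpha+1)(\alpha+2))$. For $S,\varrho>0$, differentiation gives
\begin{equation}\label{eq:local}
 \min_{\varepsilon>0}\bigl(\varepsilon^2S^2+c_\alpha\varrho\,\varepsilon^{-\alpha}\bigr)=\Pin S^{2\theta}\varrho^{1-\theta},
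 \qquad\text{attained at }\varepsilon^{\alpha+2}=\frac{\alpha c_\alpha\varrho}{2S^2}.
\end{equation}
Define
\[
 g=\varrho^\nu\Big/\!\int\varrho^\nu,\qquad S=\gamma_{p'}g^{1/p},\qquad
 v_*=\Pin\gamma_{p'}^{2\theta}\|\varrho\|_\nu^{1-\theta},\qquad v=v_*g^{2/q}.
\]
Then $v(x)$ is the minimum in \eqref{eq:local}. Let $\varepsilon(x)$ be the minimizer, and introduce the symbols
\[
 a=(1-\varepsilon/t)_+,\qquad b=t^{-2}(t/\varepsilon-1)_+ .
\]
They satisfy $a=t^2b/(1+t^2b)$ and $(1-a)t=\min\{t,\varepsilon\}$. Integration gives
\begin{equation}\label{eq:identities}
 \langle b\rangle=S^2,\qquad\langle a\rangle=v,\qquad\langle a^2\rangle=c_\alpha\varrho\,\varepsilon^{-\alpha}=(1-\theta)v,\qquad\varepsilon^2S^2=\theta v .
\end{equation}
In the present units, \eqref{eq:formula} reads $R_{p,q}\to\gamma_q^2v_*$.

\medskip\noindent\textbf{The pilot experiment.}
Let $E$ be spanned by eigenfunctions with eigenvalues in $[1/K,K]$, with $\dim E\asymp n$, and let $P$ be the projection onto $E$. By the minimax theorem (A2), the minimax risk for estimating $TU$, where $U=Pu$, is the supremum of the Bayes risks over all priors on $P\mathcal B_p$. Fix such a prior, and fix $\delta\in(0,1)$ and $0<h\le h_0\coloneqq\delta/(4K^2)$.

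By adding and subtracting multiples of an auxiliary Gaussian vector, we split the data in $E$ into
\[
 Y'=TU+(n\delta)^{-1/2}\xi',\qquad Y''=TU+(n(1-\delta))^{-1/2}\xi'',
\]
with independent standard Gaussian noises. The noise in $T^{-1}Y'$ has covariance at most $P/(4nh_0)$. Adding further noise and a Brownian bridge, we therefore generate from $Y'$ the process
\[
 Y_t=tU+n^{-1/2}B_t,\qquad 0\le t\le4h_0,
\]
where $B$ is a Brownian motion in $E$. Draw independent times $s$ and $s'-s$, uniformly from $[h_0,2h_0]$ and $[h,2h]$ respectively. Let $\F$ be generated by $s$ and $(Y_t)_{t\le s}$, and let $\F'$ be generated by $s,s'$ and $(Y_t)_{t\le s'}$. Put
\[
 \bar U=\E[U\mid\F'],\qquad W=U-\bar U,\qquad\Sigma=\E[W\otimes W\mid\F'].
\]

\begin{lemma}\label{lem:pilot}
Assume \eqref{eq:N3}, and let $1<p\le\infty$ and $1\le q<\infty$. Let $L$ and $A$ be $\F$-measurable self-adjoint operators on $E$ with uniformly bounded norms. Let $T'$ be a deterministic self-adjoint operator on $E$ with $\|T-T'\|\to0$. The following statements hold as $n\to\infty$, uniformly in the prior.
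\begin{itemize}
\item[(a)] $\|\E\Sigma\|=O(1/n)$, $\E\|\Sigma\|_{\HS}^2=O(1/n)$, and $\|\diag(L\Sigma L)\|_{[k]}=O(1)$ for all $k<\infty$.
\item[(b)] $\E\tr(L\Sigma)\le\gamma_{p'}\|\diag(L\Sigma L)\|_{[p'/2]}^{1/2}+o(1)$.
\item[(c)] The estimator $\hat f=T\bar U+A(Y''-T\bar U)$ satisfies $\|\hat f-TU\|_{[q]}^2=\gamma_q^2\|\diag D\|_{[q/2]}+o(1)$, where
\[
 D=(I-A)T'\Sigma T'(I-A)+\frac{A^2}{n(1-\delta)} .
\]
\end{itemize}
\end{lemma}

\medskip\noindent\textbf{Upper bound under (i).}
Let $q\le2\le p$. Estimate the coordinates with $t_j\ge K$ by the data, and those with $t_j<1/K$ by zero. The two errors have $[q]$-norm at most $K^{-\alpha/2}+o(1)$ and $1/K$. For the remaining coordinates, run the pilot experiment on the space $E$ of Lemma~\ref{lem:calculus}.

Consider the positive functional $\tau(c)=\tr(\Op(c)\,\E\Sigma)$ on symbols. If $F\ge0$ and $k\le2$, Jensen's inequality for the probability density $g$ gives $\|F\|_{[k/2]}\le\E\int g^{1-2/k}F$. Together with Lemmas~\ref{lem:calculus}(b) and \ref{lem:pilot}(a), this yields
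\begin{equation}\label{eq:tau}
 \|\diag(\Op(c)\Sigma\Op(c))\|_{[k/2]}\le\tau(g^{1-2/k}c^2)+o(1).
\end{equation}
Take $c=g^{1-2/p}$ and $k=p'$, so that $g^{1-2/k}c^2=c$. Lemma~\ref{lem:pilot}(b) gives $\tau(c)\le\gamma_{p'}\tau(c)^{1/2}+o(1)$, and hence
\[
 \tau(g^{1-2/p})\le\gamma_{p'}^2+o(1).
\]
Now use Lemma~\ref{lem:pilot}(c) with $A=\Op(a)$, and apply Jensen's inequality to $\diag D$ in the same way. We obtain
\[
 \gamma_q^{-2}\|\hat f-TU\|_{[q]}^2\le\tau(g^{1-2/q}\varepsilon^2)+\frac1{1-\delta}\int g^{1-2/q}\langle a^2\rangle+o(1).
\]
By \eqref{eq:identities}, we have $g^{1-2/q}\varepsilon^2=\theta v_*\gamma_{p'}^{-2}g^{1-2/p}$, and the integral equals $(1-\theta)v_*$. The right-hand side is therefore at most $v_*/(1-\delta)+o(1)$. Letting $\delta\to0$ and $K\to\infty$ proves $\limsup R_{p,q}\le\gamma_q^2v_*$.

\medskip\noindent\textbf{Lower bound under (i).}
This step does not use $q\le2\le p$. In particular, when $\varrho\equiv1$ and $g\equiv1$, it applies to all $1<p\le\infty$ and $1\le q<\infty$.

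Take $K$ so large that $S_K=\langle b\rangle_K^{1/2}\le S$ is bounded away from zero. Let $G$ be the centered Gaussian element of $E$ with covariance $\Op(b)/n$, and let $k(x,y)$ be its covariance kernel. We have $\iint k^2=O(1/n)$, and $\iint k^4=o(1/n)$ by \eqref{eq:N3} and \eqref{eq:monotone}. Thus
\begin{equation}\label{eq:cube}
 \iint|k|^3=o(1/n).
\end{equation}
Fix $\delta\in(0,1)$. By duality and approximation, there is an odd $\chi\in C_c^\infty(\R)$ such that the $L^p$ norm of $\chi(\zeta)$ is less than $1/\gamma_{p'}$ and
\[
 \beta\coloneqq\E\zeta\chi(\zeta)=\E\chi'(\zeta)\in(1-\delta,1).
\]
Our prior is the law of $u=S_K\chi(G/S_K)$. For $p=\infty$, it is supported in $\mathcal B_p$. For $p<\infty$, Lemma~\ref{lem:calculus}(c) shows that $\E\|u\|_p^p$ has a limit smaller than one, and the Poincar\'e inequality (A3) shows that $\|u\|_p^p$ has variance $O(1/n)$. Hence $u\in\mathcal B_p$ with probability tending to one.

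We claim that the remainder $u-\beta G$ carries negligible information. Write it as $(\beta_n-\beta)G+u_3$, where $\beta_n(x)=\E\chi'(G(x)/S_K(x))$ is bounded and tends to $\beta$ in measure. The Hermite expansion of $u_3(x)$ in $G(x)$ starts at degree three. Since $\chi'''$ is bounded, (A4) gives $|\E u_3(x)u_3(y)|\le C|k(x,y)|^3$. Put $\sigma_j^2=\E\langle u-\beta G,\phi_j\rangle^2$. For each fixed $t>0$, \eqref{eq:cube} implies
\[
 \sum_{t_j\ge t}\sigma_j^2\le2\E\|(\beta_n-\beta)G\|_2^2+2C\iint|e_t|\,|k|^3\to0 .
\]
As $\sum_j\sigma_j^2=O(1)$, it follows that $\sum_j\min\{t_j,H\}^2\sigma_j^2\to0$ for each fixed $H$. Combine this with $\ln(1+t^2z)\le2\ln_+(t/H)+\min\{t,H\}^2z$ and \eqref{eq:N2}, and let $H\to\infty$. The result is
\begin{equation}\label{eq:info}
 \sum_j\ln\bigl(1+nt_j^2\sigma_j^2/\delta\bigr)=o(n).
\end{equation}

Give the statistician the two observations
\[
 Y_1=\beta TG+\sqrt{(1-\delta)/n}\,\xi^{(1)},\qquad Y_2=T(u-\beta G)+\sqrt{\delta/n}\,\xi^{(2)},
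\]
with independent white noises. Their sum has the law of the original data. By \eqref{eq:info} and (A5), we have $\mathrm I(G;Y_2)=o(n)$. Moreover, the best coordinatewise linear estimate of $T(u-\beta G)$ from $Y_2$ has mean squared error $o(1)$. This follows from \eqref{eq:info} and $z/(1+z)\le\ln(1+z)$.

Let $Z=\beta TG-\E[\beta TG\mid Y_1]$. It is Gaussian and independent of $Y_1$, and its covariance $\Sigma_Z$ satisfies $\|\Sigma_Z\|\le1/n$ and
\[
 \|n\Sigma_Z-\Op(a_\delta)\|\to0,\qquad a_\delta=\frac{(1-\delta)\beta^2t^2b}{1-\delta+\beta^2t^2b}\ge(1-\delta)^3a .
\]
Since $Y_1$ and $Y_2$ are independent given $G$, we have $\mathrm I(Z;Y_1,Y_2)\le\mathrm I(G;Y_2)=o(n)$. Talagrand's inequality, in the form \eqref{eq:coupling}, provides a copy $Z'$ of $Z$ that is independent of $(Y_1,Y_2)$ and satisfies $\|Z-Z'\|_{[2]}\to0$. Thus $Tu$ equals $Z'$ plus a function of $(Y_1,Y_2)$, up to an error whose $[2]$-norm tends to zero.

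The truncated loss $\Phi_H(z)=\min\{|z|,H\}^q$ is bounded and Lipschitz, and $z\mapsto\E\Phi_H(Z'(x)-z)$ is minimal at zero. Consequently, uniformly over all estimators,
\[
 \E\int\Phi_H(\hat f-Tu)\ge\int\E\Phi_H\bigl(\langle a_\delta\rangle_K^{1/2}\zeta\bigr)-o(1).
\]
The event $u\notin\mathcal B_p$ contributes $o(1)$ to the left-hand side. Letting $H,K\to\infty$ and $\delta\to0$, we conclude that $\liminf R_{p,q}^{q/2}\ge\gamma_q^q\int v^{q/2}=\gamma_q^qv_*^{q/2}$. Hence (i) implies (ii), which trivially implies (iii).

\medskip\noindent\textbf{Necessity of (i).}
Let $p=2$, $1\le q<2$, and $t_0=2\sup\varepsilon$. Consider a sequence of noise levels along which the energy at $t_0\lambda_\kappa$ stays bounded away from zero. If (i) fails, such a sequence exists, since any small $\lambda$ can serve as $\lambda_\kappa$ for $\kappa=\lambda/\sqrt{M(\lambda)}$. If $\liminf\En>0$, every sequence qualifies. It suffices to show that $\liminf R_{2,q}>\gamma_q^2v_*$ along the sequence. We do so by a cubic perturbation of the Gaussian prior. Below, $c$ and $C$ are positive constants that do not depend on the large parameter $K$ or the small parameter $\eta$.

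Let $G=G_1+G_2$, with independent centered Gaussian summands of covariance $\Op(b)/(2n)$, and put
\[
 \Xi=\Op(b)P\bigl(G_1^3-3(\E G_1^2)G_1\bigr),\qquad u=G-\eta\,\Xi .
\]
The symbols $a$, $b$, and $tb$ are bounded and vanish for $t<\inf\varepsilon$. Hence $\|\Xi\|_{[2]}+\|T'\Xi\|_{[2]}\le C$. The quantities $\|G\|_2^2$, $\langle G,\Xi\rangle$, and $\|G_1^3-3(\E G_1^2)G_1\|_2^2$ have variance $O(1/n)$ by (A3). The first has mean at most $1+o(1)$, and the second has mean zero. Therefore $\|u\|_2\le\rho\coloneqq1+C\eta^2$ with probability tending to one.

The signal is $T'u$. Put $A=\Op(a)$ and
\[
 Y^0=T'G+n^{-1/2}\xi,\qquad Y=Y^0-\eta T'\Xi,\qquad Z=T'G-AY^0 .
\]
Thus $Y$ is the observation in $E$, and the other coordinates are pure noise. The Gaussian vector $Z$ is independent of $Y^0$ and has covariance $A/n$.

\emph{Step 1: the perturbation increases the risk of $AY$ to first order.}
Let $k$ now be the kernel of $\Op(\varepsilon b)/n=(I-A)T'\Op(b)/n$. Then $\E Z(x)G_1(y)=k(x,y)/2$, and $T'u-AY=Z-\eta(I-A)T'\Xi$. The fourth distributional derivative of $|z|^q$ has mean $q(q-2)\gamma_q^q\sigma^{q-4}$ under the law of $\sigma\zeta$. Convexity of $|z|^q$ and three Gaussian integrations by parts give
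\begin{equation}\label{eq:first-order}
 \E|(T'u-AY)(x)|^q\ge\gamma_q^q\sigma(x)^q+\frac{\eta}{8}\,q(2-q)\gamma_q^q\,\sigma(x)^{q-4}\,n\int k(x,y)^4d\mu(y)
\end{equation}
wherever $\sigma(x)^2\coloneqq n^{-1}\diag A(x)$ is positive. We have $\sigma\le C$, and by Lemma~\ref{lem:calculus}(c) the set $X_n=\{\sigma\ge c\}$ has measure tending to one.

By assumption, $\iint e_{t_0}^4\ge cn^3$, whereas (W2) gives $\iint e_t^4\le Ct^{-3\alpha}n^3$ for fixed $t$ and large $n$. So $\iint(e_{t_0}-e_{t_*})^4\ge cn^3$ for a sufficiently large fixed $t_*$. For large $K$ and $n$, we have $\Op(\varepsilon b)\ge c(P_{t_0}-P_{t_*})$, and \eqref{eq:monotone} gives $n\iint k^4\ge c$. Also $n\int k(x,y)^4d\mu(y)\le C$ for almost every $x$. Integrating \eqref{eq:first-order} therefore yields
\begin{equation}\label{eq:gain}
 \E\int_{X_n}|T'u-AY|^q\ge\gamma_q^q\int\langle a\rangle_K^{q/2}+c\eta-o(1).
\end{equation}

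\emph{Step 2: no estimator improves on $AY$ by more than $C\eta^2$.}
Write $Z=Z_1+Z_2$, where
\[
 Z_1=\E[Z\mid G_1,Y^0]=(I-A_2)T'G_1+(A_2-A)Y^0,\qquad A_2=\Op\Bigl(\frac{t^2b}{2+t^2b}\Bigr).
\]
Then $Z_1$ is independent of $Y^0$. Further, $Z_2$ is independent of $(G_1,Y^0)$ and has covariance $A_2/n\ge A/(2n)$. For $x\in X_n$, the smoothed loss $\Phi_x(z)=\E|z+Z_2(x)|^q$ is therefore even and satisfies $0\le\Phi_x''\le C$.

Let $\tilde Z_1$ be obtained from $Z_1$ by replacing $Y^0$ with $Y$. Given $G_1$, the vector $Y$ is a translate of $Y^0$, whose conditional covariance is at least $P/n$. So the relative entropy of $(G_1,Y)$ with respect to $(G_1,Y^0)$ is at most $C\eta^2n$. The same bound holds for $(\tilde Z_1,Y)$ with respect to $(Z_1,Y^0)$. By the chain rule and \eqref{eq:coupling}, there is a copy $Z'$ of $Z_1$, independent of $Y$, with $\|\tilde Z_1-Z'\|_{[2]}\le C\eta$. Hence $F=Z_1-\eta(I-A)T'\Xi$ satisfies $\|F-Z'\|_{[2]}\le C\eta$.

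Write an arbitrary estimator of finite risk as $\hat f=AY+J(Y)$. Both $F$ and $Y$ are functions of $(G_1,Y^0)$. For almost every $x\in X_n$, with all functions evaluated at $x$,
\begin{align*}
 \E|T'u-\hat f|^q=\E\Phi_x(F-J)&\ge\E\bigl[\Phi_x(Z')+\Phi_x'(Z')(F-Z'-J)\bigr]\\
 &=\E\bigl[\Phi_x(Z')+\Phi_x'(Z')(F-Z')\bigr]\ge\E\Phi_x(F)-C\,\E(F-Z')^2 .
\end{align*}
The second equality holds because $\Phi_x'(Z')$ is centered and independent of $Y$. Since $\E\Phi_x(F)=\E|T'u-AY|^q$, \eqref{eq:gain} shows that the Bayes risk is at least
\begin{equation}\label{eq:bayes}
 \gamma_q^q\int\langle a\rangle_K^{q/2}+c\eta-C\eta^2-o(1).
\end{equation}

\emph{Step 3: conclusion.}
If $\|u\|_2\le\rho$, then $T'u\in\rho\,T\mathcal B_2$ and $\|T'u\|_q\le K\rho$. Replacing $\hat f$ by zero whenever $\|\hat f\|_q>2K\rho$ does not increase the loss at these signals. After this replacement the loss has a bounded second moment, so the event $\|u\|_2>\rho$ contributes $o(1)$. By scaling and monotonicity in the noise level, the minimax risk over $\rho\,T\mathcal B_2$ is at most $\rho^2R_{2,q}$. Thus $\rho^qR_{2,q}^{q/2}$ is bounded below by \eqref{eq:bayes}. Letting $K\to\infty$ gives
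\[
 \liminf R_{2,q}^{q/2}\ge(1+C\eta^2)^{-q}\bigl(\gamma_q^qv_*^{q/2}+c\eta-C\eta^2\bigr).
\]
For small $\eta$, this exceeds $\gamma_q^qv_*^{q/2}$. It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:calculus}]
Partition $[1/K,K)$ into half-open intervals with left endpoints $t_i'$, and let $Q_i$ be the corresponding spectral projections of $T$. The operators
\[
 T'=\sum_it_i'Q_i,\qquad \varrho'=\sum_iQ_i\varrho Q_i
\]
commute, and the spectrum of $\varrho'$ lies in $[\inf\varrho,\sup\varrho]$. For a fixed partition, \eqref{eq:N1} gives $\|\varrho P-\varrho'\|_{\HS}^2=o(n)$. This remains true if the mesh tends to zero slowly enough. Define $\Op$ as the joint functional calculus of $(\varrho',T')$. Then (a) is clear. Statement (b) follows for powers of $\varrho$ by telescoping, and in general by polynomial approximation.

For (c), it suffices by uniform approximation to treat $c=w(x)\varphi(t)$. By (b) and the Cauchy--Schwarz inequality, $\|\diag\Op(c)-w\diag\varphi(T')\|_1=o(n)$. Replace $T'$ by $T$, approximate $\varphi$ by step functions, and apply \eqref{eq:N1}.
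\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pilot}]
Put $Z=n^{-1/2}(B_{s'}-B_s)/(s'-s)$. Since $U+Z$ is $\F'$-measurable, we have $W=\E[Z\mid\F']-Z$. Given $\F$ and $s'$, the vector $Z$ is centered Gaussian with covariance at most $P/(nh)$. With \eqref{eq:N1}, this gives $\|\E\Sigma\|=O(1/n)$ and
\begin{equation}\label{eq:moments}
 \|L'W\|_{[k]}=O\bigl(\sup\|L'\|\bigr),\qquad k<\infty,
\end{equation}
for every $\F$-measurable operator $L'$. The density of $s'$ is at most $1/h_0$. Hence (A6), applied to $\sqrt n\,U$, gives $n^2\E\|\Sigma\|_{\HS}^2\le h_0^{-2}\dim E$. This proves (a).

Condition on $\F$, and apply Theorem~\ref{thm:bvm} to $(nh/\dim E)^{1/2}U$ and the observation $U+Z$, scaled in the same way. Its hypotheses follow from \eqref{eq:N1}, \eqref{eq:N3}, and \eqref{eq:monotone}. Its conclusion is uniform in the prior and in the operator. Thus, for uniformly bounded $L'$, the law of $(L'W)(x)$ given $\F'$ differs from the centered normal law of the same variance by a $\mathcal W_k$-distance whose $[k]$-norm tends to zero.

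Since $U\in P\mathcal B_p$ and $LW\in E$, we have
\[
 \E\tr(L\Sigma)=\E\langle U,LW\rangle\le\|LW\|_{[p']},
\]
and (b) follows. Finally,
\[
 \hat f-TU=-(I-A)TW+(n(1-\delta))^{-1/2}A\xi'' .
\]
By \eqref{eq:moments}, we may replace $T$ with $T'$ on the right. Given $\F'$, the second term is Gaussian and independent of the first. This proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bvm}}\label{sec:proof-bvm}

Put $V=\sqrt N\,U$ and $\psi_x=N^{-1/2}L^*e(x,\cdot)$, so that $(LU)(x)=\langle V,\psi_x\rangle$ and $\|\psi_x\|_2^2\le C_0$. Realize the observations for all $t$ through $Y_t=tV+B_t$, with natural filtration $(\F_t)$. The law of $V$ given $\F_t$ depends only on $Y_t$. Let $\mathsf K_j^t$ be its cumulant tensor of order $j$, and put $\mathsf k_j^t(x)=\langle\mathsf K_j^t,\psi_x^{\otimes j}\rangle$. We will show that, for $j\ge3$,
\begin{equation}\label{eq:cumulants}
 \int_1^2\E\|\mathsf k_j^t\|_1\,dt\le C\,\En_0^{1/(4j+4)},
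\end{equation}
where $C$ depends only on $j$ and $C_0$.

\emph{Step 1: expected cumulant tensors.}
Let $V$ have any law, and observe $y=V+h^{-1/2}\xi$. The posterior is an exponential family with natural parameter $hy$. Its cumulant tensors are therefore derivatives of its mean $m(y)$:
\[
 \mathsf K_j=h^{-(j-1)/2}\,\nabla_\xi^{\,j-1}\bigl(m(V+h^{-1/2}\xi)-V\bigr),\qquad j\ge2 .
\]
Up to a constant factor, these are the conditional cumulants of $\xi$, so they have finite moments of all orders. Bessel's inequality (A4) in the variable $\xi$ gives
\[
 \|\E[\mathsf K_j\mid V]\|_{\HS}^2\le(j-1)!\,h^{1-j}\,\E\bigl[\|m-V\|_2^2\bigm|V\bigr].
\]
Moreover, $m-V=h^{-1/2}(\xi-\E[\xi\mid y])$ has mean square at most $N/h$. Apply these bounds with the posterior at time $t$ as the prior. We obtain
\begin{equation}\label{eq:tensor}
 \|\E[\mathsf K_j^{t+h}\mid\F_t]\|_{\HS}^2\le(j-1)!\,N h^{-j}.
\end{equation}

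\emph{Step 2: averages of point evaluations.}
For $j\ge3$ and $|w|\le1$, the bound $\|L\|\le1$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:frame}
 \Bigl\|\int w(x)\psi_x^{\otimes j}d\mu(x)\Bigr\|_{\HS}^2\le N^{-j}\iint|e|^j
 \le\frac{C_0^{j-3}}{N^3}\Bigl(\iint e^2\iint e^4\Bigr)^{1/2}\le\frac{C_0^{j-3}\sqrt{\En_0}}N .
\end{equation}
Take the $\F_t$-measurable function $w=\operatorname{sgn}\mathsf k_j^t$. When \eqref{eq:tensor} and \eqref{eq:frame} are combined, the dimension cancels:
\begin{equation}\label{eq:later}
 \E\int w\,\mathsf k_j^{t+h}\le Ch^{-j/2}\En_0^{1/4}.
\end{equation}

\emph{Step 3: stability in time.}
For a Hilbert-space-valued martingale $(m_t)$, orthogonality of increments gives
\begin{equation}\label{eq:martingale}
 \int_{t_1}^{t_2}\E\|m_{t+h}-m_t\|^2dt\le h\sup_t\E\|m_t\|^2 .
\end{equation}
For $t\ge1$, the number $\mathsf k_j^t(x)$ is the conditional cumulant of $\langle V-Y_1,\psi_x\rangle=-\langle B_1,\psi_x\rangle$. This variable is centered Gaussian with variance at most $C_0$. So $\mathsf k_j^t(x)$ is a fixed polynomial in finitely many martingales, namely the conditional moments, each of which has bounded moments of all orders. By \eqref{eq:martingale},
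\[
 \int_1^2\E\|\mathsf k_j^{t+h}-\mathsf k_j^t\|_1\,dt\le C\sqrt h .
\]
Adding \eqref{eq:later} and choosing $h=\En_0^{1/(2j+2)}$ proves \eqref{eq:cumulants}.

\emph{Step 4: conclusion.}
Given $H,\eta'>0$, there is an integer $i$ with the following property. Every law with variance at most $H$, and with cumulants of orders $3,\dots,i$ bounded in modulus by $1/i$, is within $\mathcal W_k$-distance $\eta'$ of the matching normal law. Otherwise, a subsequence of centered counterexamples would have all its moments converge to those of a normal law, and would therefore converge in $\mathcal W_k$. By Step 3, the centered moments of $\pi_x$ have bounded expectations. Markov's inequality and \eqref{eq:cumulants} now show that $\mathcal W_k(\pi_x,\pi_x^{\mathrm G})\to0$ in $\mathbb P\otimes\mu$-measure as $\En_0\to0$, uniformly in $X$, $E$, $U$, and $L$. The same moment bounds make its $k$-th power uniformly integrable. \qed

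\subsection{Proof of Theorem~\ref{thm:products}}\label{sec:proof-products}

\textbf{Elliptic operators.}
Conditions (W1) and (W2) follow from (A7). Put $Q=T^{-1/s}$, $\Lambda=\lambda^{-1/s}$, and $\Lambda_j=\lambda_j^{-1/s}$. Since $\varrho$ is smooth, $[Q,\varrho]$ is bounded. The identity $(Q-\Lambda_j)\varrho\phi_j=[Q,\varrho]\phi_j$ gives
\[
 \|(I-P_\lambda)\varrho\phi_j\|_2\le\frac C{\Lambda-\Lambda_j},\qquad\Lambda_j<\Lambda .
\]
Only $o(M(\lambda))$ indices satisfy $\Lambda-\sqrt\Lambda\le\Lambda_j\le\Lambda$, so (W3) follows.

For $f$ in the range of $P_\lambda$, elliptic regularity gives $\|f\|_{H^l}\le C_l\Lambda^l\|f\|_2$. The Gagliardo--Nirenberg inequality then gives $\|\nabla f\|_\infty\le C\Lambda^{1+d/2}\|f\|_2$. Taking $f=e_\lambda(x,\cdot)$, we find that $e_\lambda(x,y)\ge c\Lambda^d$ whenever $\operatorname{dist}(x,y)\le c/\Lambda$. Hence $\iint e_\lambda^4\ge c\Lambda^{3d}$, which proves (a).

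\medskip\noindent\textbf{Tensor products.}
By induction and scaling, it suffices to consider two factors of norm at most one, with
\[
 M_1\sim c_1e^ww^b,\qquad M_2\sim c_2e^w,\qquad w=\alpha\ln\lambda^{-1},\quad b\ge0 .
\]
Let $A_w$ be the projection $P_\lambda$ of $T_1$. Fix $\eta>0$, and let $B_j$ be the spectral projection of $T_2$ for $j\eta\le\alpha\ln\lambda^{-1}<(j+1)\eta$. With $F_j=A_{w-j\eta}\otimes B_j$, the projection $P_\lambda$ of the product satisfies
\[
 \sum_{j\ge0}A_{w-(j+1)\eta}\otimes B_j\le P_\lambda\le F\coloneqq\sum_{j\ge0}F_j .
\]
For fixed $J$, the terms with $j<J$ or $w-j\eta<J$ have total rank $O(e^ww^b)$. Summing the other terms gives
\[
 \operatorname{rank}F\sim\frac{e^\eta-1}\eta\cdot\frac{c_1c_2}{b+1}\,e^ww^{b+1}.
\]
The rank of the lower projection is asymptotically $e^{-\eta}$ times this.

Put $\varrho=\varrho_1\otimes\varrho_2$. As $j$ and $w-j\eta$ tend to infinity, the hypotheses on the factors show that $\|\diag F_j-\varrho\operatorname{rank}F_j\|_1$ and $\|(I-F_j)\varrho F_j\|_{\HS}^2$ are $o(\operatorname{rank}F_j)$. Both quantities are subadditive under orthogonal sums of projections, so the same holds for $F$. Letting $\eta\to0$ gives the asymptotics of $M$, the convergence in (W2), and (W3). The pointwise bound in (W2) follows by applying the bounds for the two factors in succession.

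For the energy, take $\eta=1$ and use \eqref{eq:monotone}. Let $j_1\le j_2\le j_3\le j_4$. In each tensor factor, bound two of the four kernels in $L^\infty$ and the other two in $L^2$. The integral of $|F_{j_1}F_{j_2}F_{j_3}F_{j_4}|$, a pointwise product of kernels, is then at most
\[
 Cw^{3b}e^{3w-j_3-j_4-(j_1+j_2)/2}\cdot e^{j_1+j_2+(j_3+j_4)/2}\le Cw^{3b}e^{3w}e^{-(j_4-j_1)/2}.
\]
Summation over $j_i\le w$ gives $\iint e_\lambda^4\le Cw^{3b+1}e^{3w}\le CM^3w^{-2}$.

Finally, $\lambda_\kappa^2\sim\kappa^2M(\lambda_\kappa)$ implies $\alpha\ln\lambda_\kappa^{-1}\sim\theta\ln\kappa^{-2}$. Solving for $\lambda_\kappa$ and applying Theorem~\ref{thm:main} gives \eqref{eq:product-risk}. \qed

\subsection{Proof of Theorem~\ref{thm:mixed}}\label{sec:proof-mixed}

Theorem~\ref{thm:products} applies with $\alpha=1/r$, $c_i=1/\pi$, and $\varrho\equiv1$. In the normalization of Section~\ref{sec:proof-main}, the claim is that $R_{p,q}\to\gamma_q^2\gamma_{p'}^{2\theta}\Pin$, and the lower bound was proved there. For the upper bound, put $p_0=\min\{p,2\}$ and $q_0=\max\{q,2\}$, so that $\theta q_0<p_0$.

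For $\mathbf j\in\N^d$, the dyadic block with index $\mathbf j$ is $\{k\in\Z^d:\lfloor2^{j_i-1}\rfloor\le|k_i|<2^{j_i}\}$. Let $\Delta_l$ be the projection onto the blocks with $|\mathbf j|\coloneqq j_1+\dots+j_d=l$. Choose the integer $m$ so that $2^{-rm}\asymp\lambda_\kappa$. Then $n\asymp2^mm^{d-1}$. Fix a large integer $J$.

\medskip\noindent\textbf{High frequencies.}
Here we use thresholding, as in \cite{DJKP}. For $l>J$, the function $f_l=\Delta_{m+l}Tu$ satisfies $\|f_l\|_{p_0}\le C2^{-rl}$ by (A8). At each point, it is observed in Gaussian noise $Z_l(x)$ of variance $\sigma_l^2\le C2^ll^{d-1}$. Estimate $f_l(x)$ by soft thresholding at level $l\sigma_l$. The error is at most $\min\{|f_l|,2l\sigma_l\}+(|Z_l|-l\sigma_l)_+$. Its $[q_0]$-norm is therefore at most
\[
 C2^{-rlp_0/q_0}(l\sigma_l)^{1-p_0/q_0}+C\sigma_le^{-l^2/(2q_0)}.
\]
This is summable in $l$ because $q_0<p_0(2r+1)$. So the total error from $l>J$ tends to zero as $J\to\infty$, uniformly in $n$.

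\medskip\noindent\textbf{Low frequencies.}
Put $\ell=\lfloor\sqrt m\rfloor$. For $|\mathbf j|=m$ and $\min_ij_i\ge2\ell$, let the \emph{column} $\Gamma_{\mathbf j}$ be the union of the blocks with indices $\mathbf j+(0,\dots,0,l)$, $|l|\le J$. Let $\Gamma$ be the union of the columns. At most $(C2^{-J}+o(1))n$ frequencies lie outside $\Gamma$ in blocks with $|\mathbf j|\le m+J$. We estimate the coefficients at these frequencies by the data. The error is Gaussian at each point, and its $[q]$-norm is at most $C2^{-J/2}+o(1)$.

It remains to treat the space $E$ of real trigonometric polynomials with frequencies in $\Gamma$. The pilot experiment applies to $E$, with $K$ depending on $J$.

\medskip\noindent\textbf{Phase-space cells.}
Cut each column, symmetrically in the signs of the coordinates, into boxes $\beta$ with side lengths $2^{j_i-\ell}$. The functions
\[
 \psi_{\beta,y}(x)=|\beta|^{-1/2}\sum_{k\in\beta}e^{2\pi ik\cdot(x-y)},\qquad y\in\prod_{i=1}^d\bigl(2^{\ell-j_i}\Z/\Z\bigr),
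\]
form an orthonormal basis of the complexification of $E$. A \emph{cell} is a pair $\iota=(\mathbf j,y)$. Let $\Pi_\iota$ be the projection onto the span of the $\psi_{\beta,y}$ with $\beta\subset\Gamma_{\mathbf j}$. These projections are real, have equal rank, and sum to $P$. We write $N_{\mathrm c}$ for the number of cells and $\av$ for an average. For a random array, we put $\|d\|_{[k]}=(\E\av_\iota|d_\iota|^k)^{1/k}$.

The function $F_\iota=|\psi_{\beta,y}|^2$ is a translated Fej\'er kernel that does not depend on $\beta$. It satisfies $\int F_\iota=1$ and $\av_\iota F_\iota\equiv1$.

Let $T'$ be the multiplier that equals $\lambda_\kappa^{-1}\prod_i|2\pi k_i^\beta|^{-r}$ on $\beta$, where $k^\beta$ is the corner nearest to the origin. Then $\|T-T'\|\to0$ on $E$, and $T'$ commutes with every $\Pi_\iota$. The corners of different columns are related by dyadic dilations of determinant one. So $T'$ has the same eigenvalues on all cells, and \eqref{eq:N1} gives
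\begin{equation}\label{eq:cell-trace}
 \frac{N_{\mathrm c}}n\tr\bigl(\Pi_\iota(1-\varepsilon/T')_+^2\bigr)=\frac1n\tr(1-\varepsilon/T')_+^2\le c_\alpha\varepsilon^{-\alpha}+o(1).
\end{equation}
This is uniform in $\varepsilon>0$, since the middle term is bounded and monotone in $\varepsilon$.

We claim that multiplication operators are almost scalar on cells. Precisely, with $w_\iota=\int wF_\iota$,
\begin{equation}\label{eq:scalar}
 \Bigl\|PwP-\sum_\iota w_\iota\Pi_\iota\Bigr\|_{\HS}^2=o(n)\qquad\text{uniformly in }\|w\|_2\le1 .
\end{equation}
By orthogonality, the left-hand side equals
\begin{equation}\label{eq:two-terms}
 \sum_{z\in\Z^d}|\hat w(z)|^2\,|\Gamma\cap(\Gamma-z)|-|\Gamma|\av_\iota w_\iota^2 .
\end{equation}
Let $H_{\mathbf j}=\{z:|z_i|<2^{j_i-2\ell}\text{ for all }i\}$. We compare both terms with $|\Gamma|\av_{\mathbf j}\sum_{z\in H_{\mathbf j}}|\hat w(z)|^2$.

Fix $z$. Because $d\ge2$, only a fraction $O(\ell/m)$ of the columns have $2^{j_i-2\ell}\le|z_i|\le2^{j_i+2\ell}$ for some $i$. Consider any other column, and suppose that $z\notin H_{\mathbf j}$. Then every $k\in\Gamma_{\mathbf j}$ satisfies
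\[
 \prod_i|k_i+z_i|\ge2^{m+2\ell-d(J+2)}>2^{m+J},
\]
so $k+z\notin\Gamma$. The first term in \eqref{eq:two-terms} thus exceeds the comparison quantity by at most $o(n)$.

Next fix a column, and let $F=F_{(\mathbf j,0)}$. The discrete Fourier coefficient of $y\mapsto w_{(\mathbf j,y)}$ at $z\in H_{\mathbf j}$ is $\sum_{z'}\hat F(z')\hat w(z')$, where $z'$ runs over the residue class of $z$ modulo the side lengths of the boxes. The weights $\hat F(z')$ are nonnegative and sum to one, and $\hat F(z)\ge1-d2^{-\ell}$. Distinct points of $H_{\mathbf j}$ lie in distinct classes. Parseval's identity gives
\[
 \av_yw_{(\mathbf j,y)}^2\ge\sum_{z\in H_{\mathbf j}}|\hat w(z)|^2-4d\,2^{-\ell},
\]
and \eqref{eq:scalar} follows.

We use \eqref{eq:scalar} in dual form. Let $D\ge0$ be a random operator on $E$ such that $\E\|D\|_{\HS}^2=O(1/n)$ and $\diag D$ is bounded in every $[k]$-norm. Put $d_\iota=N_{\mathrm c}\tr(\Pi_\iota D)$. Pairing \eqref{eq:scalar} with $D$ shows that $\|\diag D-\av_\iota d_\iota F_\iota\|_{[2]}\to0$. The positive part of this difference is at most $\diag D$, so it tends to zero in every $[k]$-norm. By Jensen's inequality,
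\begin{equation}\label{eq:majorize}
 \|\diag D\|_{[k]}\le\|d\|_{[k]}+o(1),\qquad1\le k<\infty .
\end{equation}
By Lemma~\ref{lem:pilot}(a), this applies to the operators in parts (b) and (c) of that lemma.

\medskip\noindent\textbf{Posterior variances of the cells.}
Put
\[
 c_\iota=N_{\mathrm c}\tr\bigl(\Pi_\iota\operatorname{Cov}(U\mid\F)\bigr),\qquad c_\iota'=N_{\mathrm c}\tr(\Pi_\iota\Sigma).
\]
These are the total conditional variances, given $\F$ and $\F'$, of the Gaussian vector $(N_{\mathrm c}/n)^{1/2}\Pi_\iota B_{h_0}/h_0$. The moments of its norm are bounded independently of $n$ and $h$. Apply \eqref{eq:martingale} to its conditional mean and to the conditional mean of its squared norm. This gives $\|c-c'\|_{[1]}\le C\sqrt h$. By interpolation, $\|c-c'\|_{[k]}\to0$ as $h\to0$, uniformly in $n$, for every $k$. From now on, $o(1)$ refers to the limit $n\to\infty$ followed by $h\to0$.

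Fix $\eta>0$, and put $\omega_\iota=(c_\iota+\eta)^{p_0/2-1}$ and $\Omega=\E\av_\iota\omega_\iota c_\iota$. Apply Lemma~\ref{lem:pilot}(b) with $L=\sum_\iota\omega_\iota\Pi_\iota$. Since $p'\le p_0'$ and $p_0'\ge2$, \eqref{eq:majorize} gives
\[
 \Omega\le\gamma_{p'}\|\omega^2c\|_{[p_0'/2]}^{1/2}+o(1)\le\gamma_{p'}\Omega^{1/p_0'}+o(1).
\]
The last step uses $(\omega_\iota^2c_\iota)^{p_0'/2}\le\omega_\iota c_\iota$. Hence $\Omega\le\gamma_{p'}^{p_0}+o(1)$. As $\eta\omega_\iota\le\eta^{p_0/2}$, we get
\begin{equation}\label{eq:budget}
 \E\av_\iota(c_\iota+\eta)^{p_0/2}\le\gamma_{p'}^{p_0}+\eta^{p_0/2}+o(1).
\end{equation}

\medskip\noindent\textbf{The estimator.}
Let $\varepsilon_\iota$ be the minimizer in \eqref{eq:local} for $S^2=c_\iota+\eta$ and $\varrho=1$. It is $\F$-measurable and bounded in terms of $\eta$. Apply Lemma~\ref{lem:pilot}(c) with
\[
 A=\sum_\iota(1-\varepsilon_\iota/T')_+\Pi_\iota .
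\]
Since $\|(I-A)T'\Pi_\iota\|\le\varepsilon_\iota$, the bounds \eqref{eq:cell-trace} and \eqref{eq:majorize} give
\begin{align*}
 (1-\delta)\gamma_q^{-2}\|\hat f-TU\|_{[q]}^2
 &\le\|\varepsilon^2c'+c_\alpha\varepsilon^{-\alpha}\|_{[q_0/2]}+o(1)\\
 &\le\Pin\|(c+\eta)^\theta\|_{[q_0/2]}+o(1)\le\Pin\|c+\eta\|_{[p_0/2]}^\theta+o(1).
\end{align*}
The last step uses $\theta q_0<p_0$. Insert \eqref{eq:budget}, and let $\eta,\delta\to0$ and then $J\to\infty$. All bounds are uniform in the prior, so (A2) gives $\limsup R_{p,q}\le\gamma_q^2\gamma_{p'}^{2\theta}\Pin$. \qed

\subsection{Proof of Corollary~\ref{cor:iso}}\label{sec:proof-iso}

The first assertion is a case of Theorem~\ref{thm:products}(a). For fixed $d$, the frequencies with eigenvalue at least $\lambda$ fill a Euclidean ball. By Riemann sums, $\En(\lambda)$ tends to $\mathbb P(|X_1+X_2-X_3|\le1)$, where the $X_i$ are independent and uniform in the unit ball of $\R^d$. This probability tends to zero as $d\to\infty$, because $|X_1+X_2-X_3|^2\to3$ in probability.

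Consequently, \eqref{eq:N1}--\eqref{eq:N3} hold, with $\varrho\equiv1$, along any sequence $(d,\kappa_d)$ for which $\kappa_d\to0$ fast enough. This follows by a diagonal argument for rational $t$ and by monotonicity for all $t$. The upper and lower bounds of Section~\ref{sec:proof-main} use only these relations, and their constants do not otherwise depend on the space $X$. Hence $R_{p,q}^{(d)}(\kappa_d)/R_{2,2}^{(d)}(\kappa_d)\to\gamma_q^2\gamma_{p'}^{2\theta}$ along every such sequence. This is the second assertion. \qed

\appendix
\section{Review of Auxiliary Results}\label{sec:review}

\begin{itemize}
\item[(A1)] \emph{Pinsker's theorem} \cite{Pin}, \cite[Section~3]{All}. Put $I_j(\varepsilon)=\int_\varepsilon^\infty M(\lambda)\lambda^{-j}d\lambda$. Then $R_{2,2}(\kappa)\sim\kappa^2\varepsilon I_2(\varepsilon)$, where $\varepsilon$ solves $\kappa^2(2I_3(\varepsilon)-I_2(\varepsilon)/\varepsilon)=1$. Under (W1), Karamata's theorem gives $I_j(\varepsilon)\sim\varepsilon^{1-j}M(\varepsilon)/(\alpha+j-1)$ for $j\ge1$. This yields \eqref{eq:pinsker} and, for $j=1$, \eqref{eq:N2}.

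\item[(A2)] \emph{Minimax theorem} \cite{LeCam,John}. Consider a finite-dimensional Gaussian shift model with a compact parameter set, and a loss that is the $q$-th power of a norm of the error, $q\ge1$. The minimax expected loss equals the supremum of the Bayes risks. Randomization does not reduce either quantity.

\item[(A3)] \emph{Poincar\'e and Talagrand inequalities} \cite{Tal}. Let $\pi$ be a finite-dimensional Gaussian law whose covariance has norm at most $\sigma^2$. Then $\operatorname{Var}_\pi F\le\sigma^2\E_\pi\|\nabla F\|^2$, and $\mathcal W_2(\pi',\pi)^2\le2\sigma^2\mathrm{KL}(\pi'\|\pi)$ for every law $\pi'$. Apply the latter to conditional laws. For any pair $(Z,Y)$, it provides, on an extended probability space, a vector $Z'\sim\pi$ that is independent of $Y$ and satisfies
\begin{equation}\label{eq:coupling}
 \E\|Z-Z'\|^2\le2\sigma^2\,\E\,\mathrm{KL}\bigl(\operatorname{law}(Z\mid Y)\,\|\,\pi\bigr).
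\end{equation}

\item[(A4)] \emph{Hermite expansions.} Let $\xi$ be standard Gaussian, and let $F$ be smooth and vector-valued, with all derivatives square integrable. The Hermite coefficient tensor of order $j$ is $\E\nabla^jF(\xi)/j!$, so $\|\E\nabla^jF(\xi)\|_{\HS}^2\le j!\,\E\|F(\xi)\|^2$. For jointly Gaussian centered scalars $G_1,G_2$ with covariance $k$,
\[
 \E F_1(G_1)F_2(G_2)=\sum_{j\ge0}\frac{k^j}{j!}\,\E F_1^{(j)}(G_1)\,\E F_2^{(j)}(G_2).
\]
The third derivative of this series in $k$ is $\E F_1'''(G_1)F_2'''(G_2)$. Hence the sum over $j\ge3$ has modulus at most $\|F_1'''\|_\infty\|F_2'''\|_\infty|k|^3/6$.

\item[(A5)] \emph{Gaussian channels.} If $Y_j=V_j+\sigma\xi_j$, with standard white noise independent of $V$, then $\mathrm I(V;Y)\le\frac12\sum_j\ln(1+\E V_j^2/\sigma^2)$.

\item[(A6)] \emph{Posterior covariance} \cite{Eld,EM}. Let $V$ be a bounded random vector in $\R^N$, and let $\Sigma_t$ be its conditional covariance given $tV+B_t$. Then $\frac d{dt}\E\tr\Sigma_t=-\E\|\Sigma_t\|_{\HS}^2$ and $\E\tr\Sigma_t\le N/t$. In particular, $\int_{t_0}^\infty\E\|\Sigma_t\|_{\HS}^2dt\le N/t_0$.

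\item[(A7)] \emph{Pointwise Weyl law} \cite{See,Hor}. For an elliptic operator $T$ as in Section~\ref{sec:appl}, the power $T^{-1/s}$ is a classical elliptic pseudodifferential operator of order one. Moreover, $e_\lambda(x,x)\sim V(x)\lambda^{-d/s}$ uniformly in $x$.

\item[(A8)] \emph{Hyperbolic layers} \cite{DTU}. For the operator \eqref{eq:mixed} and $1<p<\infty$, the Littlewood--Paley and Marcinkiewicz theorems give $\|\Delta_lTu\|_p\le C2^{-rl}\|u\|_p$, with $C$ independent of $l$.
\end{itemize}

\end{document}
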